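\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{summarytheorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{Quasi-isometry of Free-by-Cyclic Groups Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no algorithm decides whether two free-by-cyclic groups are quasi-isometric. This holds for mapping tori of automorphisms of a free group of one fixed rank, even when the automorphisms grow at most quadratically.

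The groups we use are HNN extensions of tubular groups over cyclic subgroups, so Cashen's algorithm for tubular groups cannot be extended through one more level of cyclic splittings. We encode a linear system over a free group in a pair of such groups, which are quasi-isometric exactly when the system has a bounded integer solution. We then reduce the halting problem to the existence of such a solution.
\end{abstract}

\section{Introduction}

A standard way to classify groups up to quasi-isometry is to cut them into simpler pieces and ask when maps of the pieces can be assembled. Whyte did this for graphs of infinite cyclic groups \cite{Why01}, and Behrstock and Neumann for graph manifold groups \cite{BN08}. Cashen did it for tubular groups, which are built from copies of $\Z^2$ glued along cyclic subgroups \cite{Cas10}. In the tubular case an error accumulates as one moves from piece to piece, and the problem is to keep it bounded. Cashen gave an algorithm that decides whether this is possible.

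One would like to repeat the process, gluing groups that are already understood along further cyclic subgroups. The best known groups with such a hierarchy are the mapping tori $F_r\rtimes_\Phi\Z$ of polynomially growing automorphisms $\Phi$ of a free group $F_r$ of finite rank. We call the mapping torus of any automorphism of $F_r$ \emph{free-by-cyclic}.

We show that decidability is lost at the first step beyond tubular groups. The error then becomes an integer vector, and it can be made to obey arbitrary linear equations.

Let $F_0$ be a free group of finite rank. A \emph{linear system} over $F_0$ has finitely many unknown functions $x_i\colon F_0\to\Z$ and finitely many equations
\[
\lambda_1x_{i_1}(g\gamma_1)+\dots+\lambda_lx_{i_l}(g\gamma_l)=n\qquad\text{for all }g\in F_0,
\]
where $\lambda_j,n\in\Z$ and $\gamma_j\in F_0$. From a linear system we construct a tubular group $J$, two line patterns in $J$, and two free-by-cyclic groups $G^0$ and $G$, which are HNN extensions of $J$ along these patterns. The results of Section~\ref{S:qi} amount to the following.

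\begin{summarytheorem}
For every linear system these conditions are equivalent:
\begin{enumerate}
\item The groups $G^0$ and $G$ are quasi-isometric.
\item Some quasi-isometry of $J$ takes the first line pattern to the second.
\item The linear system has a bounded solution.
\end{enumerate}
\end{summarytheorem}

In Section~\ref{S:bounded} we show that the third condition is undecidable. Call an automorphism of $F_r$ \emph{triangular} if it conjugates each basis element by a word in the preceding basis elements.

\begin{maintheorem}
Let $S\subset\mathbb{N}$ be recursively enumerable. There are a rank $r$ and computable sequences $\Phi_n,\Phi_n'$ of triangular automorphisms of $F_r$, each growing at most quadratically, such that
\[
F_r\rtimes_{\Phi_n}\Z\ \text{ is quasi-isometric to }\ F_r\rtimes_{\Phi'_n}\Z\quad\iff\quad n\in S.
\]
In particular, no algorithm decides whether two free-by-cyclic groups are quasi-isometric.
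\end{maintheorem}

\subsection{Previous Work}

For arbitrary finite presentations quasi-isometry is undecidable, because finiteness is. Arzhantseva, Lafont and Minasyan draw attention to the problem within natural classes of groups \cite{ALM}. Free-by-cyclic groups lack the usual sources of undecidability. They satisfy a quadratic isoperimetric inequality \cite{BG10}, and they are coherent \cite{FH99}, so they do not contain $F_2\times F_2$. Conjugacy of unipotent polynomially growing outer automorphisms is decidable \cite{FH19}.

Macura proved that the degree of polynomial growth is a quasi-isometry invariant of the mapping torus \cite{Mac02}. Button studied the tubular groups that are free-by-cyclic \cite{But15}, and Tao classified the tubular groups with one vertex and one loop \cite{Tao26}. The class of free-by-cyclic groups was recently shown not to be quasi-isometrically rigid \cite{FbC26}. I know of no earlier undecidability result for quasi-isometry within this class.

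Cashen and Martin reduce the classification of groups with two-ended splittings, under rigidity hypotheses, to that of vertex groups with line patterns \cite{CM17}. We show that this relative problem is undecidable for tubular vertex groups. Reading a Whitehead graph from a line pattern, as we do in Lemma~\ref{L:lines}, is modeled on Cashen and Macura \cite{CM11}. Our quasi-isometries imitate Dyubina's quasi-isometries of wreath products \cite{Dyu00}.

Section~\ref{S:bounded} borrows two ideas. Blondel and Tsitsiklis used a reset matrix to turn a threshold condition into boundedness of matrix products \cite{BT00}. Monniaux used a parabola to rule out polyhedral invariants for a non-terminating program \cite{Mon19}.

\section{Preliminaries}

\subsection{Coarse Geometry}

Finitely generated groups carry word metrics, and $N_R$ denotes the closed $R$-neighborhood. The \emph{line pattern} generated by finitely many infinite order elements $w_i$ is the family of all cosets $g\gen{w_i}$. A quasi-isometry \emph{takes one line pattern to another} if it sends each coset of the first to within finite Hausdorff distance of a coset of the second, and its coarse inverse does the same in the other direction.

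\begin{lemma}\label{L:cosets}
Let $X$ and $Y$ be left cosets of subgroups of a finitely generated torsion-free group. Then $N_R(X)\cap N_R(Y)$ is finite for all $R$ if and only if the stabilizers of $X$ and $Y$ intersect trivially.
\end{lemma}
\begin{proof}
The common stabilizer acts freely on $N_R(X)\cap N_R(Y)$, which is nonempty for large $R$. It has finitely many orbits: if $gp,g'p\in X$ and $gq,g'q\in Y$, then $g'g^{-1}$ stabilizes both cosets.
\end{proof}

\subsection{Bass-Serre Theory}

Actions on trees are without inversions; see \cite{Ser03} for background. We use the following form of a standard fact.

\begin{lemma}\label{L:axis}
Let $I=[p,p']$ be a nondegenerate segment in a tree. Let $c$ and $c'$ be automorphisms whose only fixed points in $I$ are $p$ and $p'$, respectively. Then $w=c(c')^{-1}$ is hyperbolic. Its axis contains $cI\cup I\cup c'I$ and is the union of the $\gen{w}$-translates of $cI\cup I$.
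\end{lemma}
\begin{proof}
The path through $cp',p,p',c'p$ does not backtrack, and $w$ takes the ordered pair $(p',c'p)$ to $(cp',p)$.
\end{proof}

\subsection{Rigidity Results}

In this paper a \emph{tubular group} is the fundamental group of a finite graph of groups with vertex groups $\Z^2$ and edge groups $\Z$, in which the edge groups at each vertex span that vertex group rationally. This is a special case of the definition in \cite{Cas10}. We call the left cosets of the vertex groups \emph{flats}.

\begin{theorem}[Mosher--Sageev--Whyte {\cite[Theorem 1.6]{MSW11}}; see {\cite[Section 3.1]{Cas10}}]\label{T:MSW}
Let $f$ be a quasi-isometry between tubular groups. There are a constant $R$ and a bijection $f_\#$ between their sets of flats such that $f(X)$ is within Hausdorff distance $R$ of $f_\#(X)$ for every flat $X$.
\end{theorem}

We also need the quasi-isometry invariance of JSJ decompositions, in the case of one rigid vertex.

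\begin{theorem}[Papasoglu \cite{Pap05}; see {\cite[Section 2]{CM17}}]\label{T:JSJ}
Let $G$ and $G'$ be finitely presented, torsion-free, one-ended groups. Suppose each splits as a finite graph of groups with one vertex and infinite cyclic edge groups. Suppose the vertex groups $J$ and $J'$ contain $F_2\times\Z$ and do not split over a cyclic subgroup relative to the edge groups. If $G$ and $G'$ are quasi-isometric, then some quasi-isometry $J\to J'$ takes the line pattern of edge groups of $J$ to that of $J'$.
\end{theorem}

\section{The Groups of a Diagram}

\subsection{Definition and First Properties}

Let $F=F_0*\gen{s,s'}$, where $\gen{s,s'}$ is free of rank two, and let $H=F\times\gen{t}$.

\begin{definition}\label{D:diagram}
A \emph{diagram} $\D$ consists of:
\begin{enumerate}
\item a finite simple bipartite graph $\Delta$ without isolated vertices, with each edge oriented from its white vertex to its black vertex;
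\item a \emph{label} $\nu_e\in H$ for each edge $e$, such that the labels generate $H$;
\item a partition of the vertices into \emph{blocks}, and for each block $\beta$ a \emph{direction} $a_\beta\in\{s^kt\mid k\geq1\}$, such that adjacent vertices lie in blocks with different directions.
\end{enumerate}
\end{definition}

Take a letter $b_\beta$ for each block, a letter $c_u$ for each vertex, and letters $y_e,z_e$ for each edge. For an edge $e$ from $u$ to $v$ put
\[
w_e=c_u\,\nu_e\,c_v^{-1}\,\nu_e^{-1}.
\]
Define
\begin{align*}
J(\D)&=\gen{H,\ b_\beta,\ c_u\mid [b_\beta,a_\beta]=1,\ [c_u,b_\beta]=1\text{ for }u\in\beta},\\
G(\D)&=\gen{J(\D),\ y_e,\ z_e\mid [y_e,w_e]=[z_e,w_e]=1}.
\end{align*}
The group $J(\D)$ does not depend on the labels. The \emph{line pattern of $\D$} is the pattern in $J(\D)$ generated by the $w_e$.

\begin{proposition}\label{P:torus}
The group $G(\D)$ is the mapping torus of a triangular automorphism $\Phi$ of $F_r$, where
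\[
r=\operatorname{rank}F+\#\{\text{blocks}\}+\#\{\text{vertices}\}+2\,\#\{\text{edges}\}.
\]
The automorphism grows at most quadratically and can be computed from $\D$.
\end{proposition}
\begin{proof}
Let $\phi\colon G(\D)\to\Z$ take the value $1$ on $t$, on each $b_\beta$, and on $c_u$ for white $u$. Let it vanish on the other generators. Order the generators as follows: $t$, the basis of $F$, the $b_\beta$, the $c_u$, and the $y_e,z_e$. Each generator $x\neq t$ comes with exactly one relation $[x,\rho]=1$. Here $\rho$ is one of $t,a_\beta,b_\beta,w_e$, so it is a word in earlier generators with $\phi(\rho)=1$. Replace $x$ by $\hat x=x\rho^{-\phi(x)}$.

By induction, the earlier generators and relations present a mapping torus with stable letter $t$. So we can compute a word $\omega$ in the earlier hatted letters with $\rho=\omega t$. The new relation becomes $t\hat xt^{-1}=\omega^{-1}\hat x\omega$, which completes the induction.

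Now $\Phi^n(\hat x)$ is the conjugate of $\hat x$ by $\rho^nt^{-n}$. If $a_\beta=s^kt$, then for $\rho=t,a_\beta,b_\beta$ this element is $1$, $s^{kn}$, $\hat b_\beta^{\,n}s^{kn}$, respectively. Thus the letters in $J(\D)$ grow at most linearly. For $\rho=w_e$ the element is $\omega\Phi(\omega)\cdots\Phi^{n-1}(\omega)$, where $\omega$ is a word in those letters, so it has length $O(n^2)$.
\end{proof}

In particular $G(\D)$ is torsion-free.

\subsection{The Derived Graph}\label{S:derived}

The \emph{derived graph} $L(\D)$ has a vertex $(h,u)$ for each $h\in H$ and each vertex $u$ of $\Delta$. For each edge $e$ from $u$ to $v$ it has an edge from $(h,u)$ to $(h\nu_e,v)$. It covers $\Delta$ and need not be connected. A \emph{class} is a set of vertices of the form $h\gen{a_\beta}\times\beta$.

Let $K(\D)$ be the group with a generator $b_C$ for each class, a generator $c_p$ for each vertex of $L(\D)$, and generators $y_\varepsilon,z_\varepsilon$ for each edge. Its relations are
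\[
[c_p,b_C]=1\ \text{ for }p\in C,\qquad
[y_\varepsilon,c_pc_q^{-1}]=[z_\varepsilon,c_pc_q^{-1}]=1\ \text{ for }\varepsilon\text{ from }p\text{ to }q.
\]
The group $H$ acts freely on $L(\D)$ on the left, and the class $\gen{a_\beta}\times\beta$ has stabilizer $\gen{a_\beta}$. Keeping one generator and one relation from each orbit gives
\begin{equation}\label{E:semi}
G(\D)=K(\D)\rtimes H.
\end{equation}
The point of this description is that $K(\D)$ depends only on the oriented graph $L(\D)$ and its partition into classes.

\subsection{The Tree of P--sets}

Put $J=J(\D)$, $E=\gen{s,t}$ and $E_\beta=\gen{a_\beta,b_\beta}$. Then $J$ is tubular, with these vertex groups. An edge with group $\gen{a_\beta}$ joins $E$ to $E_\beta$. The basis elements of $F$ other than $s$ are stable letters of loops at $E$ with group $\gen t$. The $c_u$ with $u\in\beta$ are stable letters of loops at $E_\beta$ with group $\gen{b_\beta}$.

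For each direction $a$ that occurs in $\D$, and each block $\beta$, let
\[
P_a=\gen a\times\gen{s,\ b_\beta\ (a_\beta=a)},\qquad
P_\beta=\gen{b_\beta}\times\gen{a_\beta,\ c_u\ (u\in\beta)}.
\]
The presentation exhibits $J$ as a finite tree of groups. In it $E$ is adjacent to $H$ and to every $P_a$, and $E_\beta$ is adjacent to $P_{a_\beta}$ and $P_\beta$. The edge groups are $E$ and the $E_\beta$. Each of $H,P_a,P_\beta$ is the product of its infinite cyclic center with a nonabelian free group on the displayed generators.

Let $T$ be the Bass-Serre tree, whose vertices are left cosets. This is Cashen's tree of P--sets. We call the cosets of $E$ \emph{main flats}, the cosets of the $E_\beta$ \emph{side flats}, and the other vertices \emph{P--sets}. The cosets of $H$ are \emph{sheets}, and $o$ denotes the sheet $H$. The \emph{fiber} of a P--set is the center of its stabilizer. It fixes every adjacent flat.

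\begin{proposition}[Properties of $T$]\label{P:tree}\hfill
\begin{enumerate}
\item The stabilizers of two flats at distance $2$ intersect in the fiber of the P--set between them. The stabilizers of flats at distance at least $4$ intersect trivially.
\item Fibers of distinct P--sets intersect trivially.
\item Side flats have valence $2$, and main flats have valence at least $3$. Sheets are the P--sets all of whose neighbors are main flats. Each main flat is adjacent to exactly one sheet.
\end{enumerate}
\end{proposition}
\begin{proof}
Modulo the fiber, the flats adjacent to a P--set are the cosets in a free group of cyclic subgroups generated by distinct basis elements. Distinct cosets of this kind have trivially intersecting stabilizers. Also, the fibers of distinct P--sets adjacent to one flat intersect trivially. This gives (1).

An element of two distinct fibers fixes two flats at distance at least $4$, which gives (2). Item (3) is read from the tree of groups, since at least two directions occur.
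\end{proof}

For $h\in H$ and $u\in\beta$ define side flats $X(h,u,\pm)=hc_u^{\pm1}E_\beta$. The geodesic from $o$ to $X(h,u,\pm)$ is
\begin{equation}\label{E:geodesic}
o,\quad hE,\quad hP_{a_\beta},\quad hE_\beta,\quad hP_\beta,\quad hc_u^{\pm1}E_\beta.
\end{equation}
Since $H\cap E_\beta=\gen{a_\beta}$, the vertex $hE_\beta$ determines, and is determined by, the class of $(h,u)$. The cosets $a_\beta^kc_u^{\pm1}\gen{a_\beta}$ in the free factor of $P_\beta$ are all distinct. Therefore $X$ is injective.

\begin{lemma}\label{L:lines}
Each $w_e$ is hyperbolic on $T$. Call the $J$-translates of the axes of the $w_e$ \emph{lines}. Consider the lines that pass within distance $1$ of $o$, and for each of them the pair of its vertices at distance $5$ from $o$. These pairs are exactly
\[
\{X(p,+),X(q,+)\}\quad\text{and}\quad\{X(p,-),X(q,-)\},
\]
where $p$ and $q$ are adjacent vertices of $L(\D)$.
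\end{lemma}
\begin{proof}
Let $e$ go from $u\in\beta$ to $v\in\beta'$, and write $\nu=\nu_e$. Since $a_\beta\neq a_{\beta'}$, the geodesic $I$ from $P_\beta$ to $\nu P_{\beta'}$ is
\[
P_\beta,\ E_\beta,\ P_{a_\beta},\ E,\ o,\ \nu E,\ \nu P_{a_{\beta'}},\ \nu E_{\beta'},\ \nu P_{\beta'},
\]
with $o$ and $\nu E$ omitted when $\nu\in E$.

Lemma~\ref{L:axis} applies to $c=c_u$ and $c'=\nu c_v\nu^{-1}$. So $w_e$ has an axis $\ell$, which contains $I$, $X(1,u,+)$ and $X(\nu,v,+)$. The line $c^{-1}\ell$ is the axis of $c^{-1}c'$. By the same lemma it contains $I$, $X(1,u,-)$ and $X(\nu,v,-)$. Translating by $H$ gives all the listed pairs.

Conversely, suppose $g\ell$ passes within distance $1$ of $o$. It contains a main flat adjacent to $o$, and this flat lies in $g'I$, where $g'=gw_e^k$ or $g'=gw_e^kc$ for some $k$. Every main flat in $g'I$ is adjacent to the sheet $g'o$. Hence $g'o=o$, so $g'\in H$, and $g\ell$ is $g'\ell$ or $g'c^{-1}\ell$.
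\end{proof}

\section{Quasi-isometries Between the Groups}\label{S:qi}

In Section~\ref{S:induced} we show that a quasi-isometry induces an isomorphism between two copies of one derived graph and two copies of the other. In Section~\ref{S:encode} we choose diagrams for which such an isomorphism solves a given linear system. In Section~\ref{S:build} we turn a bounded solution into a quasi-isometry.

\subsection{Induced Isomorphisms}\label{S:induced}

\begin{lemma}\label{L:elliptic}
If $G(\D)$ acts on a tree $Y$ with cyclic, possibly trivial, edge stabilizers, then $J(\D)$ fixes a vertex.
\end{lemma}
\begin{proof}
The center of a subgroup $F_2\times\Z$ is elliptic. Otherwise the subgroup would preserve an axis, and a noncyclic subgroup would fix that axis pointwise. So the fibers and the $w_e$ are elliptic. The stabilizer of a flat $X$ is virtually generated by two commuting fibers, so it fixes a vertex $\eta(X)$ of $Y$. This vertex is unique, because $\Z^2$ fixes no edge. Thus $\eta$ is equivariant.

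Let $(X_i)_{i\in\Z}$ be the consecutive flats on the axis of $w_e$ in $T$. The segment $[\eta(X_i),\eta(X_{i+1})]$ is fixed by the fiber of the P--set between $X_i$ and $X_{i+1}$. By Proposition~\ref{P:tree}(2), no two of these segments share an edge. If any of them were nondegenerate, their concatenation would be a bi-infinite geodesic translated by $w_e$. But $w_e$ is elliptic on $Y$. So $\eta$ is constant on the flats of every line.

By Lemma~\ref{L:lines} and \eqref{E:geodesic}, for each $u\in\beta$ some line contains $E$, $E_\beta$ and $c_uE_\beta$. Hence $b_\beta$ and $c_u$ fix $\eta(E)$. Some line contains $E$ and $\nu_eE$, so each $\nu_e$ fixes $\eta(E)$. These elements generate $J(\D)$.
\end{proof}

\begin{corollary}\label{C:pattern}
If $G(\D)$ and $G(\D')$ are quasi-isometric, then some quasi-isometry $J(\D)\to J(\D')$ takes the line pattern of $\D$ to that of $\D'$.
\end{corollary}
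\begin{proof}
We check the hypotheses of Theorem~\ref{T:JSJ} for the splitting with stable letters $y_e,z_e$. A splitting of $J(\D)$ over a cyclic subgroup relative to the $w_e$ would extend to $G(\D)$, so it is trivial by Lemma~\ref{L:elliptic}.

If $G(\D)$ acts on a tree with trivial edge stabilizers, the vertex fixed by $J(\D)$ is the only vertex fixed by $w_e$. So $y_e$ and $z_e$ fix it too. By Stallings' Theorem, $G(\D)$ is one-ended.
\end{proof}

Let $L^\pm(\D)=L(\D)\times\{+,-\}$ be the disjoint union of two copies of $L(\D)$. Its classes are the sets $C\times\{+,-\}$, where $C$ is a class of $L(\D)$.

\begin{proposition}\label{P:induced}
Suppose a quasi-isometry $f\colon J(\D)\to J(\D')$ takes the line pattern of $\D$ to that of $\D'$. After composing $f$ with a left translation, there is a class preserving isomorphism of unoriented graphs $\Psi\colon L^\pm(\D)\to L^\pm(\D')$ such that the $H$-coordinate of $\Psi(h,u,\pm)$ is uniformly close to $f(h)$.
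\end{proposition}
\begin{proof}
Theorem~\ref{T:MSW} gives a bijection $f_\#$ of flats. By Lemma~\ref{L:cosets} and Proposition~\ref{P:tree}(1), two flats are at distance $2$ if and only if their images are. The P--sets correspond to the maximal sets of flats that are pairwise at distance $2$. So $f_\#$ extends to an isomorphism $T\to T'$. It takes sheets to sheets, by Proposition~\ref{P:tree}(3), and we translate so that it takes $o$ to the base sheet of $T'$.

The vertices $f_\#(gE)$ and $f(g)E$ of $T'$ are uniformly close. The map $g\mapsto gE$ sends each coset of the line pattern to within finite Hausdorff distance of the corresponding line. Lines at finite Hausdorff distance in a tree are equal, so $f_\#$ is a bijection on lines.

Lemma~\ref{L:lines} now shows that $\Psi=X^{-1}\circ f_\#\circ X$ is a graph isomorphism. It preserves classes because $f_\#$ preserves the geodesics \eqref{E:geodesic}.

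Suppose $\Psi(h,u,\pm)=(h',u',\epsilon)$. The element $h$ lies within distance $1$ of both $hE$ and $X(h,u,\pm)$. So, for a uniform $R$,
\[
f(h)\in N_R(h'E)\cap N_R\bigl(X(h',u',\epsilon)\bigr).
\]
These two flats are at distance $4$ in $T'$. Hence this set is the translate by $h'$ of one of finitely many finite sets.
\end{proof}

\subsection{Encoding a Linear System}\label{S:encode}

\subsubsection{Elementary Systems}

A linear system is \emph{elementary} if each of its equations has one of the forms
\begin{align}
x_j(g\gamma)-x_i(g)&=n, \tag{I}\\
x_k(g)-x_i(g)&=\lambda\bigl(x_j(g)-x_i(g)\bigr),\qquad\lambda\geq2, \tag{II}
\end{align}
and it includes the equation $x_0(g\gamma)-x_0(g)=0$ for each basis element $\gamma$ of $F_0$.

\begin{lemma}\label{L:elementary}
From a linear system one can compute an elementary system that has a bounded solution if and only if the original does. The numbers of unknowns and of equations of each form depend only on the number of original unknowns and the numbers of terms in the original equations.
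\end{lemma}
\begin{proof}
Add the unknown $x_0$ and its equations, which make it constant. Subtracting one constant from all unknowns preserves (I) and (II), so we may assume $x_0=0$.

New unknowns can now be defined from old ones. Form (I) defines a translate $x(g\gamma)$. Form (II) with $i=0$ defines $\lambda x$ for $\lambda\geq2$. The sum $z=x+y$ is defined by $x'=2x$, $y'=2y$ and $y'-x'=2(z-x')$.

Write every original coefficient, including any zero coefficient, as a difference of two integers that are at least $2$. Each original equation then says that two defined unknowns differ by $n$, which has form (I). The new unknowns are integer-valued, and they are bounded when the old ones are.
\end{proof}

\subsubsection{The Two Diagrams}

Fix an elementary system. We build diagrams $\D^0$ and $\D$ that differ only in their labels. Start with the following oriented graph $\Delta_0$. Each edge has a label $\nu^0$ for $\D^0$ and a label $\nu$ for $\D$, and these are equal unless stated otherwise.

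\begin{itemize}
\item For each unknown $x_i$ there is a vertex $u_i$, with three loops labeled $s,s',t$.
\item For each equation (I) there is an edge from $u_i$ to $u_j$ with $\nu^0=\gamma$ and $\nu=\gamma t^n$.
\item For each equation (II) there are six new vertices $v_1,v_2,v_3,m_1,m_2,m_3$. Edges labeled $1$ join $v_1,v_2,v_3$ to $u_i,u_j,u_k$, respectively, and join $m_1$ to $m_2$ and $m_3$. The pairs $\{v_l,m_l\}$ are blocks, with directions
\[
a_1=s^{2\lambda+2}t,\qquad a_2=s^{\lambda+1}t,\qquad a_3=s^2t.
\]
\end{itemize}

To obtain $\Delta$, first subdivide every edge into four. The result is simple and bipartite, and we color the vertices of $\Delta_0$ white. Give the old label to the last of the four edges and the label $1$ to the others. Reorient all edges from white to black, inverting the label when an edge is reversed.

Next, number the vertices $1,2,3,\dots$ and attach $j$ new leaves to the $j$th vertex, by edges labeled $1$. Finally, make each vertex that is not yet in a block into a block of its own, with a direction used nowhere else.

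The labels of the loops of $\Delta_0$ at $u_0$ generate $H$, so Definition~\ref{D:diagram} is satisfied. Set
\[
J=J(\D^0)=J(\D),\qquad G^0=G(\D^0),\qquad G=G(\D).
\]

The directions were chosen so that (II) says that three lines in a flat are concurrent.

\begin{lemma}\label{L:concurrent}
For integers $\xi_1,\xi_2,\xi_3$, the three cosets $t^{\xi_l}\gen{a_l}$ have a common element if and only if $\xi_3-\xi_1=\lambda(\xi_2-\xi_1)$. The common element is then unique.
\end{lemma}
\begin{proof}
A common element has $s$-exponent $(2\lambda+2)p$ for some $p\in\Z$. The elements of the three cosets with this $s$-exponent have $t$-exponents $\xi_1+p$, $\xi_2+2p$ and $\xi_3+(\lambda+1)p$. These agree exactly when $p=\xi_1-\xi_2$ and $\xi_3-\xi_1=-\lambda p$.
\end{proof}

\subsubsection{Deriving a Solution}

\begin{proposition}\label{P:derive}
If a quasi-isometry of $J$ takes the line pattern of $\D^0$ to that of $\D$, then the system has a bounded solution.
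\end{proposition}
\begin{proof}
Take $\Psi$ from Proposition~\ref{P:induced}. A non-leaf vertex of $\Delta$ is determined by the number of adjacent leaves. So $\Psi$ commutes with projection to $\Delta$ on non-leaf vertices. Since $\Delta$ is simple, $\Psi$ takes each lift of a subdivided edge of $\Delta_0$ to a lift of the same edge, preserving its orientation.

For a vertex $u$ of $\Delta_0$, let $\psi_u(h)$ be the $H$-coordinate of $\Psi(h,u,+)$. For an edge of $\Delta_0$ from $u$ to $v$ we get $\psi_v(h\nu^0)=\psi_u(h)\nu$. The loops at $u_0$ give $\psi_{u_0}(h)=h_0h$ for a fixed $h_0$. Write $\psi_u(h)=h_0h\,\theta_u(h)$. Then
\begin{equation}\label{E:edge}
\nu^0\,\theta_v(h\nu^0)=\theta_u(h)\,\nu .
\end{equation}
Both $\psi_u(h)$ and $\psi_{u_0}(h)$ are uniformly close to $f(h)$, so $\theta_u$ takes only finitely many values.

Apply \eqref{E:edge} to the loops labeled $s$ and $s'$ at $u_i$. It shows that $\theta_{u_i}(h)$ has finitely many conjugates under $\gen{s,s'}$. So this element commutes with nontrivial powers of both $s$ and $s'$, and its $F$-coordinate is trivial. Thus $\theta_{u_i}(h)=t^{x_i(h)}$ for a bounded function $x_i\colon H\to\Z$.

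For the edge of an equation (I), relation \eqref{E:edge} reads $x_j(h\gamma)=x_i(h)+n$.

For an equation (II), it says that $\theta_{v_1},\theta_{v_2},\theta_{v_3}$ are $t^{x_i},t^{x_j},t^{x_k}$, and that $\theta_{m_1}=\theta_{m_2}=\theta_{m_3}$. The vertices $(h,v_l,+)$ and $(h,m_l,+)$ lie in one class, and so do their images. Hence $\theta_{m_l}(h)\in\theta_{v_l}(h)\gen{a_l}$ for each $l$, and Lemma~\ref{L:concurrent} gives (II).

The restrictions of the $x_i$ to $F_0$ therefore form a bounded solution.
\end{proof}

\subsection{Building Quasi-isometries}\label{S:build}

\begin{proposition}\label{P:build}
If the system has a bounded solution, then $G^0$ and $G$ are bilipschitz equivalent.
\end{proposition}
\begin{proof}
Extend the solution to $H$ using the retraction $H\to F_0$ that kills $s,s',t$. Put $\theta_{u_i}=t^{x_i}$. For each equation (II), let $\theta_{v_1},\theta_{v_2},\theta_{v_3}$ be $t^{x_i},t^{x_j},t^{x_k}$. Let all three $\theta_{m_l}(h)$ be the common element given by Lemma~\ref{L:concurrent}. Then \eqref{E:edge} holds for every edge of $\Delta_0$. Give each subdividing vertex the function $\theta$ of the initial vertex of its edge of $\Delta_0$, and give each leaf the function of its neighbor.

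Each $\theta_u$ takes finitely many values, all in $E$, and is constant on every coset $hE$. So
\[
\Psi(h,u)=(h\,\theta_u(h),u)
\]
is a bijection. By \eqref{E:edge} it is an isomorphism $L(\D^0)\to L(\D)$ over $\Delta$. If $u$ and $v$ lie in one block $\beta$, then $\theta_u(h)\in\theta_v(h)\gen{a_\beta}$. As $E$ is abelian, $\Psi$ takes classes onto classes. It therefore induces an isomorphism $\Psi_*\colon K(\D^0)\to K(\D)$.

Using \eqref{E:semi}, define a bijection $\Theta\colon G^0\to G$ by
\[
\Theta(\kappa h)=\Psi_*(\kappa)\,h\qquad(\kappa\in K(\D^0),\ h\in H).
\]
It commutes with right multiplication by $H$. Let $x$ be one of the other generators. Choose a vertex $u$ such that $x=c_u$, or $x=b_\beta$ with $u\in\beta$, or $x\in\{y_e,z_e\}$ with $e$ starting at $u$. Then $\Psi_*$ takes $hxh^{-1}$ to $h'x(h')^{-1}$, where $h'=h\theta_u(h)$. So
\[
\Theta(\kappa hx)=\Theta(\kappa h)\cdot\theta_u(h)\,x\,\theta_u(h)^{-1}.
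\]
The last factor has bounded length, so $\Theta$ is Lipschitz. The same argument applies to $\Theta^{-1}$.
\end{proof}

Lemma~\ref{L:elementary}, Corollary~\ref{C:pattern} and Propositions~\ref{P:derive} and~\ref{P:build} together prove the first Theorem of the introduction.

\section{Finding Bounded Solutions}\label{S:bounded}

A bounded integer solution takes finitely many values, so their convex hull is a polytope. We construct systems in which a computation that never halts would force this polytope to have infinitely many faces.

\subsection{Invariant Polytopes}

Let $A_1,\dots,A_k$ be rational $D\times D$ matrices, and let $N$ be a positive integer such that every $NA_i$ is integral. Let $\sigma$ be the first coordinate function of $\R^D$. A \emph{polytope} is the convex hull of a finite set. It is \emph{invariant} if each $A_i$ maps it into itself.

Let $F_0$ be free on $\gamma$ and on $\alpha_i,\alpha_i'$ for $0\leq i\leq k$. For an unknown $y\colon F_0\to\Z^D$, abbreviate
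\[
x(g)=y(g\gamma)-y(g),\qquad
W(g)=y(g\gamma^N)-y(g)=\sum_{j=0}^{N-1}x(g\gamma^j).
\]
Consider the following linear system in the coordinates of $y$:
\begin{align}
W(g\alpha_i)+W(g\alpha_i')&=2NA_i\,x(g)\qquad(1\leq i\leq k),\label{E:average}\\
\sigma\bigl(x(g)+x(g\alpha_0)+x(g\alpha_0')\bigr)&=1.\label{E:source}
\end{align}

\begin{lemma}\label{L:polytope}\hfill
\begin{enumerate}
\item If this system has a bounded solution, there is an invariant polytope on which $\sigma$ takes a positive value.
\item If there is an invariant polytope $\Pi=-\Pi$ that has rational vertices and contains $\xi_0=(1,0,\dots,0)$, then the system has a bounded solution.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take the convex hull of the values of $x$. By \eqref{E:average}, $A_ix(g)$ is an average of $2N$ values of $x$. By \eqref{E:source}, $\sigma$ is positive on some value.

(2) Let $\Pi_0$ be a positive integer multiple of $\Pi$ with integral vertices, and replace $\Pi$ by $(D+1)\Pi_0$. It still contains $0$ and $\xi_0$.

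We use the known fact that every lattice point of $N\Pi$ is a sum of $N$ lattice points of $\Pi$. To see this, let $j\geq D+1$. By Carath\'eodory's Theorem, a lattice point of $j\Pi_0$ is a nonnegative combination of at most $D+1$ vertices of $\Pi_0$, with coefficients summing to $j$. One coefficient is at least $1$, and subtracting that vertex gives a lattice point of $(j-1)\Pi_0$. Start at $j=N(D+1)$, repeat until $j=D+1$, and group the subtracted vertices $D+1$ at a time.

We define $y$ on one coset $g\gen\gamma$ at a time. On each coset we choose $x$ with values in $\Pi\cap\Z^D$, supported on $N$ consecutive elements, and put $y(g)=\sum_{j<0}x(g\gamma^j)$. Then $y$ and $W$ take values in $N\Pi\cap\Z^D$. At one chosen element of the coset we may prescribe either an arbitrary value of $x$ in $\Pi\cap\Z^D$ or an arbitrary value of $W$ in $N\Pi\cap\Z^D$.

Each pair $(g,i)$ with $0\leq i\leq k$ gives one instance of \eqref{E:average} or \eqref{E:source}. It involves three cosets, those of $g$, $g\alpha_i$ and $g\alpha_i'$. The incidence graph of cosets and instances is a tree. Indeed, it is obtained from the Cayley tree by replacing each pair of edges from $g$ to $g\alpha_i$ and $g\alpha_i'$ by a tripod, and collapsing the $\gamma$-lines.

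Start with $x=0$ on one coset and work outwards in this tree. When an instance is reached, exactly one of its three terms has been determined. Prescribe the other two as follows.
\begin{itemize}
\item In \eqref{E:average}, if $x(g)$ is known, set both values of $W$ equal to $NA_ix(g)$. This lies in $N\Pi\cap\Z^D$.
\item In \eqref{E:average}, if one value of $W$ is known, set the other equal to its negative and set $x(g)=0$.
\item In \eqref{E:source}, if one value $\xi$ of $x$ is known, set the other two equal to $-\xi$ and $\xi_0$.
\end{itemize}
This produces a solution with values in $N\Pi$.
\end{proof}

\subsection{Register Machines}

Fix a recursively enumerable set $S$. There is a register machine that, started with registers $(n,0,\dots,0)$, halts if and only if $n\in S$ \cite{Min67}. Its instructions are increments, a halt instruction, and branches of the form ``if register $j$ is zero go to $q'$; otherwise decrement it and go to $q''$''. Add a clock register that is incremented twice and decremented once before each original instruction. Add also a scratch register.

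We turn the machine into a finite directed graph, whose vertices we call states. Each edge $e$ adds a vector $\delta_e$ to the register vector $p\in\Z^d$. Negative values are allowed. Some edges, all with $\delta_e=0$, \emph{test} a register. A path from the initial state is \emph{legal} if every register is zero whenever it is tested.

An increment becomes one edge, and no edge leaves the halting state. A branch becomes an edge to $q'$ that tests register $j$, together with the following route to $q''$ through two new states:
\begin{enumerate}
\item an edge that subtracts $1$ from register $j$;
\item a loop that moves a unit from register $j$ to the scratch register, followed by an exit edge that tests register $j$;
\item a loop that moves a unit back, followed by an exit edge to $q''$ that tests the scratch register.
\end{enumerate}
We call the two new states \emph{loop states}. Only the loop and the exit edge leave a loop state.

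A legal path follows the true computation unless it reaches a loop state with the register to be tested negative. After that it can only repeat the loop. So we have:

\begin{enumerate}
\item[(M1)] If $n\in S$, there are only finitely many infinite legal paths, and each of them eventually repeats one loop.
\item[(M2)] If $n\notin S$, there is a loop state $q$, whose exit tests a register $j$, such that for every $l\geq0$ some legal path ends at $q$ with $p_j=l$.
\end{enumerate}
For (M2), note that the clock grows without bound and is counted down to zero each time it is decremented.

\subsection{The Matrices}

Let $V$ be the real vector space with one coordinate for each pair consisting of a state and a monomial of degree at most two in $p_1,\dots,p_d$. Give it the $\ell^1$-norm. Let $\mu(q,p)\in V$ list the values of these monomials at $p$ in the coordinates of the state $q$, and be zero in the other coordinates.

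For an edge $e$ from $q$ to $q'$ there is an integer matrix $U_e$ that kills the coordinates of the states other than $q$ and satisfies
\[
U_e\,\mu(q,p)=\mu(q',p+\delta_e).
\]
If $e$ tests register $j$, let $\epsilon_e\colon V\to\R$ be the coordinate $(q,p_j^2)$. Otherwise let $\epsilon_e=0$.

Fix an integer $m\geq8$ with $m\geq2\|U_e\|$ for all $e$. Let $v$ be the positive multiple with norm $\frac12$ of the vector $\mu$ of the initial configuration with input $n$. Define rational linear maps of $\R\oplus V$ by
\[
A_e(\sigma,u)=\Bigl(\sigma-\epsilon_e(u),\ \tfrac1mU_eu\Bigr),\qquad
A_*(\sigma,u)=(\sigma,\sigma v).
\]
Only the reset map $A_*$ depends on $n$.

Applying the $A_e$ along a path from the initial state takes $(1,v)$ to a point $(\sigma,\lambda\mu(q,p))$. Here $\lambda>0$ and $(q,p)$ is the configuration reached. The coordinate $\sigma$ never increases along the path, and it decreases exactly at the failed tests.

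\begin{lemma}\label{L:nonhalt}
If $n\notin S$, there is no invariant polytope on which $\sigma$ takes a positive value.
\end{lemma}
\begin{proof}
Suppose $\Pi$ is one. Rescale it so that the maximum of $\sigma$ on $\Pi$ is $1$. Applying $A_*$ shows that $(1,v)\in\Pi$. By (M2), for each $l\geq0$ the polytope contains a point $\zeta_l=(1,\lambda_l\mu(q,p))$ with $\lambda_l>0$ and $p_j=l$.

Let $e$ be the loop at $q$ and $e'$ the exit edge. By invariance, the linear functional $\sigma_i=\sigma\circ A_{e'}\circ A_e^i$ is at most $1$ on $\Pi$. We compute
\[
\sigma_i(\zeta_l)=1-\lambda_l\,m^{-i}(l-i)^2 .
\]
So the face $\Pi\cap\{\sigma_i=1\}$ contains $\zeta_l$ if and only if $l=i$. Thus $\Pi$ has infinitely many faces, which is impossible.
\end{proof}

\begin{lemma}\label{L:halt}
If $n\in S$, there is an invariant polytope $\Pi=-\Pi$ that has rational vertices and contains $(1,0)$.
\end{lemma}
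\begin{proof}
Let $O=\{(\sigma,u)\mid|\sigma|+2\|u\|\leq1\}$. Each $A_e$ changes $\sigma$ by at most $\|u\|$ and at least halves $\|u\|$. So $A_eO\subset O$, and $A_e$ does not decrease $\sigma-2\|u\|$.

Let $Z$ be the orbit of $(1,v)$ under the monoid generated by the $A_e$. Then $0\leq\sigma\leq1$ on $Z$. We will cover all but finitely many points of $Z$ by $O$ and finitely many other polytopes.

Consider an infinite legal path. By (M1) it ends by repeating a loop $e$ at a state $q$, with exit edge $e'$. Its points in $Z$ are eventually
\[
(1,\lambda m^{-l}\mu_l),\qquad \mu_l=\mu(q,p+l\delta_e),\qquad l\geq0 .
\]
Put $\mu_l'=\mu_{l+1}-\mu_l$ and $\mu''=\mu'_{l+1}-\mu'_l$. The vector $\mu''$ does not depend on $l$. Define
\[
\Sigma=\operatorname{conv}\bigl\{(1,0),\ (1,\lambda m^{-l}\mu_l),\ (1,\lambda m^{-l}\mu_l'),\ (1,\lambda m^{-l}\mu'')\bigr\}
\]
for a large $l$, to be chosen below. We have
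\[
U_e\mu_l=\mu_l+\mu_l',\qquad U_e\mu_l'=\mu_l'+\mu'',\qquad U_e\mu''=\mu''.
\]
Since $m\geq2$ and $\epsilon_e=0$, it follows that $A_e\Sigma\subset\Sigma$. The matrices of edges that do not start at $q$ send $\Sigma$ to $(1,0)\in O$.

It remains to treat $e'$. The vector $\delta_e$ has one entry $1$, one entry $-1$, and no other nonzero entries. Hence $\|\mu''\|=6$ and $\epsilon_{e'}(\mu'')=2$. Both $2\mu_l/l^2$ and $\mu_l'/l$ converge to $\mu''$. So for large $l$ each of the four points $(1,u)$ defining $\Sigma$ satisfies
\[
\|u\|\leq4\,\epsilon_{e'}(u)\leq4 .
\]
As $m\geq8$, this gives $|1-\epsilon_{e'}(u)|+\frac2m\|u\|\leq1$. Also $\|U_{e'}u\|=\|u\|$, because $\delta_{e'}=0$. Thus $A_{e'}\Sigma\subset O$.

Let $C$ be the union of $O$ with one such $\Sigma$ for each of the finitely many infinite legal paths. Every $A_e$ maps $C$ into itself. We claim that every infinite sequence of edges eventually carries $(1,v)$ into $C$.
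\begin{itemize}
\item If the sequence is not a path from the initial state, then eventually $u=0$, and the point lies in $O$.
\item If it is an illegal path, then $\sigma$ is eventually bounded away from $1$, while $u\to0$. The point enters $O$.
\item If it is a legal path, the point enters the corresponding $\Sigma$.
\end{itemize}
By K\"onig's Lemma, $Z\setminus C$ is finite.

Let $\Pi$ be the convex hull of $\pm(C\cup Z)$. It is a polytope with rational vertices, and every $A_e$ maps it into itself. Since $|\sigma|\leq1$ on $\Pi$, the map $A_*$ takes $\Pi$ into the segment joining $\pm(1,v)$, which lies in $\Pi$.
\end{proof}

\subsection{Proof of the Main Theorem}

Given $n$, compute the matrices $A_e$ and $A_*$ and form the system \eqref{E:average}, \eqref{E:source}. By Lemmas~\ref{L:polytope}, \ref{L:nonhalt} and~\ref{L:halt}, it has a bounded solution if and only if $n\in S$.

Make the system elementary by Lemma~\ref{L:elementary}, and build the diagrams $\D^0$ and $\D$. By Section~\ref{S:qi}, the groups $G^0$ and $G$ are quasi-isometric if and only if $n\in S$. Proposition~\ref{P:torus} computes triangular automorphisms $\Phi_n$ and $\Phi_n'$, of at most quadratic growth, with these mapping tori.

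The number and size of the matrices do not depend on $n$. Neither do the group $F_0$, the number of unknowns, or the numbers of terms in the equations, provided we keep terms with coefficient zero. So the numbers of vertices, edges and blocks of the diagrams do not depend on $n$. By Proposition~\ref{P:torus}, neither does the rank $r$.

Taking $S$ to be nonrecursive gives the last assertion. \qed

\section{Consequences and Examples}

\begin{example}
Let $F_0=\gen{\alpha,\alpha'}$. The equation $x(g\alpha)-x(g)=1$ has solutions, but all of them grow linearly along $\gen\alpha$. So its two groups are not quasi-isometric. This is an analogue of Cashen's maximum slope obstruction.

The equation
\[
x(g\alpha)-x(g)+x'(g\alpha')-x'(g)=1
\]
asks for an integer flow on the Cayley tree with net outflow $1$ at every vertex. Let the identity send one unit to a neighbor. Let every other vertex send one unit to each of two children if it has received a unit, and to one child otherwise. This flow is bounded, so the two groups are quasi-isometric. Averaging shows that no solution is invariant under a finite index subgroup.
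\end{example}

The Main Theorem also applies to several classes defined in other ways.

\begin{corollary}
Quasi-isometry is undecidable among coherent CAT(0) groups, and among finite graphs of tubular groups with infinite cyclic edge groups. It is also undecidable, given a tubular group with two line patterns, whether some quasi-isometry takes one pattern to the other.
\end{corollary}
\begin{proof}
By the proof of Proposition~\ref{P:torus}, $G(\D)$ is obtained from $\Z$ by repeatedly amalgamating with $\Z^2$ over an infinite cyclic subgroup. So it is CAT(0) \cite[Proposition II.11.17]{BH99}. It is coherent by \cite{FH99}. The remaining statements follow from the definition of $G(\D)$ and from the first Theorem of the introduction.
\end{proof}

\begin{corollary}
For some $r$, the set of pairs of automorphisms of $F_r$ whose mapping tori are not quasi-isometric is not recursively enumerable. Consequently:
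\begin{enumerate}
\item No uniformly computable sequence of integer-valued invariants classifies these mapping tori up to quasi-isometry.
\item No computable function of two automorphisms bounds the optimal quasi-isometry constants between their mapping tori whenever a quasi-isometry exists.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $S$ nonrecursive, so that its complement is not recursively enumerable. This gives the first assertion. Invariants as in (1) would let us enumerate the pairs that are not quasi-isometric.

A bound as in (2) would do the same. A quasi-isometry and a coarse inverse may be normalized to fix the identity. By K\"onig's Lemma, such a pair of maps with given constants exists unless it already fails to exist on some finite ball. That failure can be detected using the solution to the word problem.
\end{proof}

\begin{remark}
The construction needs both flats and the second level of cyclic splittings. It does not settle whether quasi-isometry is decidable for all linearly growing automorphisms, or for hyperbolic free-by-cyclic groups.
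\end{remark}

\end{document}
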